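\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\sF}{\mathsf F}
\newcommand{\se}{\mathsf e}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Homogenization and the electron self-energy\\
with large ultraviolet cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study a free spinless electron coupled to the quantized radiation
  field with coupling constant $\alpha$ and ultraviolet cutoff
  $\Lambda$. Lieb and Loss placed its ground state energy between
  multiples of $\Lambda^{3/2}$ and $\Lambda^{12/7}$ and conjectured
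  that the second exponent is the correct one. We prove the conjecture
  and identify the leading term. For every $\alpha>0$, the energy is
  asymptotic to $c_*\alpha^{2/7}\Lambda^{12/7}$ as $\Lambda\to\infty$,
  where $c_*=0.993\ldots$ is given by the sharp Nash inequality. Such
  an asymptotic formula was known for the infimum over product states.
  The proof treats the field as a large, rapidly oscillating potential
  and homogenizes it in an arbitrary state of low energy. We also
  obtain the sharp $N^{5/7}$ law for $N$ bosons and the exact order of
  the energy for $N$ fermions.
\end{abstract}

\paragraph{keywords:} Pauli--Fierz Hamiltonian, self-energy,
ultraviolet limit, homogenization, large potential, Nash inequality

\paragraph{AMS:} 81V10, 81Q10, 35B27.

\section{Introduction}
\label{sec:intro}

Let $\alpha>0$, $\Lambda>0$, and let $\cF$ be the bosonic Fock space
over $L^2(\R^3\times\{1,2\})$. The Pauli--Fierz Hamiltonian of a free
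spinless electron acts on $L^2(\R^3)\otimes\cF$ and reads
\begin{equation}
  \label{eq:H}
  H=\frac12\big(p+\sqrt\alpha\,A(x)\big)^2+H_f,\qquad
  H_f=\sum_{\lambda=1,2}\int|k|\,a^*_\lambda(k)a_\lambda(k)\,dk.
\end{equation}
Here, $p=-i\nabla_x$ and the vector potential is
\[
  A(x)=\frac1{2\pi}\sum_{\lambda=1,2}\int_{|k|\le\Lambda}
  \frac{v_\lambda(k)}{\sqrt{|k|}}
  \big(a_\lambda(k)e^{ik\cdot x}+a^*_\lambda(k)e^{-ik\cdot x}\big)dk,
\]
where $v_1(k)$, $v_2(k)$ and $v_3(k)=k/|k|$ form a real orthonormal
frame. We regard $H$ as a quadratic form on $D(|p|)\cap D(H_f^{1/2})$.
The self-energy $E(\alpha,\Lambda)$ is the infimum of this form over
normalized states. The infimum over normalized product states
$\varphi\otimes\psi$ is denoted by $E_{\rm prod}(\alpha,\Lambda)$.

First-order perturbation theory gives the value
$\alpha\Lambda^2/(2\pi)$ for the self-energy. Lieb and Loss \cite{LL}
showed that this is wrong for large $\Lambda$, where
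\begin{equation}
  \label{eq:LL}
  C_1\,\alpha^{1/2}\Lambda^{3/2}\le E(\alpha,\Lambda)\le
  C_2\,\alpha^{2/7}\Lambda^{12/7}.
\end{equation}
They conjectured that $12/7$ is the true exponent. We prove that it
is, and that product states also give the right constant.

Let $\varkappa=4.4934\ldots$ be the first positive root of
$\tan\varkappa=\varkappa$, and define
\begin{equation}
  \label{eq:cstar}
  c_*=\frac7{10}\Big(\frac{10\,\varkappa^3}{27\pi^2}\Big)^{2/7}
  =0.993\ldots,\qquad
  \delta=\delta(\alpha,\Lambda)=\frac\alpha\Lambda
  +\frac1{\alpha^5\Lambda^2}.
\end{equation}

\begin{theorem}
  \label{thm:main}
  There are universal constants $C,\gamma>0$ such that, whenever
  $\delta\le1$,
  \begin{equation}
    \label{eq:main}
    1-C\delta^\gamma\le
    \frac{E(\alpha,\Lambda)}{c_*\alpha^{2/7}\Lambda^{12/7}}\le
    \frac{E_{\rm prod}(\alpha,\Lambda)}{c_*\alpha^{2/7}\Lambda^{12/7}}
    \le1+C\delta^\gamma.
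  \end{equation}
  In particular, for every $\alpha>0$,
  \[
    \lim_{\Lambda\to\infty}\Lambda^{-12/7}E(\alpha,\Lambda)
    =c_*\alpha^{2/7}.
  \]
\end{theorem}

The new statement is the first inequality in \eqref{eq:main}. The
asymptotics of $E_{\rm prod}$ are due to Bach and Hach \cite{BH}. We
include a short proof of the upper bound so that the two constants are
computed in the same normalization.

Because \eqref{eq:main} is uniform in the parameters, it also locates
the cutoff at which perturbation theory stops giving the right order,
and it applies to many particles. Let
\[
  H_N=\sum_{i=1}^N\frac12\big(p_i+\sqrt\alpha\,A(x_i)\big)^2+H_f,
\]
and let $E^{\rm b}_N(\alpha,\Lambda)$ be its ground state energy on
symmetric wave functions.

\begin{theorem}
  \label{thm:cor}
  (i) There are universal constants $c,C>0$ such that, for all
  $0<\alpha\le1$ and all $\Lambda>0$,
  \[
    c\le\frac{E(\alpha,\Lambda)}
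    {\min\{\alpha\Lambda^2,\,\alpha^{2/7}\Lambda^{12/7}\}}\le C.
  \]
  (ii) If $\delta(\alpha,N\Lambda)\le1$, then
  \[
    \Big|\frac{E^{\rm b}_N(\alpha,\Lambda)}
    {c_*N^{5/7}\alpha^{2/7}\Lambda^{12/7}}-1\Big|
    \le C\,\delta(\alpha,N\Lambda)^\gamma.
  \]
\end{theorem}

The crossover thus occurs at $\Lambda\sim\alpha^{-5/2}$. Part (ii)
covers the limit $N\to\infty$ at a fixed cutoff; the lower bound for
bosons in \cite{LL} grows like $N^{1/2}$. For fermions, the energy is
of order $N\alpha^{2/7}\Lambda^{12/7}$ uniformly in $N$. This is
theorem \ref{thm:fermions} in section \ref{sec:fermions}. We do not
determine the constant for fermions, and we do not treat the coupling
of the spin to the magnetic field.

The problem has an analog in the work of Bal \cite{Bal} on
parabolic equations with a large random potential. For the Laplacian
in dimension three, he shows that a Gaussian potential of size
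$\eps^{-1}$ and correlation length $\eps$ acts in the limit as a
constant of magnitude $\int\hat R(\xi)|\xi|^{-2}d\xi$, where $\hat R$
is the power spectrum. This constant is the contraction of two
consecutive factors of the potential in the Duhamel expansion. All
other contractions vanish with $\eps$.

The same scaling is present in \eqref{eq:H}. In the trial state of
\cite{LL}, and in units of the width of the electron, the magnetic
field is Gaussian, has correlation length
$\eps\sim(\alpha/\Lambda)^{1/7}$, and is of size $\eps^{-1}$. For a
magnetic field, the above integral is the mean square of the vector
potential. The conjecture therefore says that homogenization takes
place in the ground state, so that the electron gains nothing by
following the oscillations of the field.

The expansion in \cite{Bal} is summed for short times and for a given
Gaussian law, and we have neither. We instead obtain a
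contraction by completing a square, where it appears as a
commutator with a truncated electric field. The remaining oscillations
are averaged by correctors, whose cost is controlled by the kinetic
energy alone. In rescaled units, the outcome is the homogenized
operator
\begin{equation}
  \label{eq:hom}
  -\Delta+\frac1{4m(x)}+\int m(y)\,dy,
\end{equation}
where $m$ is the local mean of the electric energy density.
Minimization over $m$ leads to the Nash inequality.

Section \ref{sec:avg} contains the rescaling, the upper bound, and the
averaging estimates. In section \ref{sec:limit}, we freeze the profile
$m$, complete the proofs of theorems \ref{thm:main} and
\ref{thm:cor}, and turn to fermions.

The closest earlier results are those of \cite{LL} and \cite{BH}; see
\cite{Spohn} for background. Besides \eqref{eq:LL}, Lieb and Loss
obtained the exponent $12/7$ for the model in which the term $p\cdot
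A$ is deleted. Bach and Hach kept that term but restricted the energy
to product states, and arrived at the variational problem
\eqref{eq:F} below. We know of no improvement of the exponent $3/2$
for $H$ itself. A commutator with the electric field already underlies
the lower bound in \eqref{eq:LL}. What we add is its truncation and
its averaging in space. The averaging step is in the spirit of the
replacement lemmas of hydrodynamic limits \cite{GPV}. The asymptotic
exactness of product states has a well-known analog for the strongly
coupled polaron \cite{DV,LT}. For recent work on the cutoff dependence
of the effective mass, which is a different question, see \cite{Fut}.

\section{Rescaling and averaging theory}
\label{sec:avg}

Throughout, $C$ denotes a universal constant. We fix a real, even
function $u\in C_c^\infty(\R^3)$ supported in the unit ball with
$\|u\|_2=1$, and write $u_r=r^{-3/2}u(\cdot/r)$. For a convolution
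kernel $K$, we write $K_\eps=\eps^{-3}K(\cdot/\eps)$. The matrix
$P(k)=I-k\otimes k/|k|^2$ is the transverse projection.

\subsection{Rescaling}

Let $H(\alpha,\Lambda;t)$ be the form \eqref{eq:H} with $H_f$ replaced
by $tH_f$. For $L>0$, the dilation $x\to Lx$, $k\to k/L$ gives a
unitary equivalence
\begin{equation}
  \label{eq:dil}
  H(\alpha,\Lambda;t)\cong L^{-2}H(\alpha,L\Lambda;Lt),
\end{equation}
which maps product states to product states. We choose
\begin{equation}
  \label{eq:param}
  \eps=\Big(\frac{4\alpha}{9\pi^3\Lambda}\Big)^{1/7},\qquad
  L=\frac1{\eps\Lambda},\qquad g=\sqrt{4\pi\alpha},\qquad
  \nu=\frac{L}{4\pi^2\eps^4}=\frac{9\pi\eps^2}{16\alpha}.
\end{equation}
These parameters satisfy
\begin{equation}
  \label{eq:rel}
  g\sqrt L=3\pi^2\eps^3,\qquad \eps^7\le\delta,\qquad \nu^7\le C\delta.
\end{equation}
We assume that $\delta\le1$. By \eqref{eq:dil}, $2L^2H$ is unitarily
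equivalent to
\begin{equation}
  \label{eq:h}
  h=\Pi^2+2LH_f,\qquad \Pi=p+g\cA(x),
\end{equation}
where
\[
  \cA(x)=\sum_{\lambda=1,2}\int_{|k|\le1/\eps}
  \frac{v_\lambda(k)}{\sqrt{2(2\pi)^3|k|}}
  \big(a_\lambda(k)e^{ik\cdot x}+a^*_\lambda(k)e^{-ik\cdot x}\big)dk.
\]
Let $\se=2L^2E$ and $\se_{\rm prod}=2L^2E_{\rm prod}$. We shall compare
both numbers with
\begin{equation}
  \label{eq:F}
  \sF=\inf\big\{\|\nabla\varphi\|_2^2+\|\varphi\|_1:\
  \varphi\in H^1(\R^3)\cap L^1(\R^3),\ \|\varphi\|_2=1\big\}.
\end{equation}

After optimization over dilations, the functional in \eqref{eq:F}
becomes a constant multiple of
$(\|\nabla\varphi\|_2^2\|\varphi\|_1^{4/3})^{3/7}$. By the theorem of
Carlen and Loss \cite{CL}, the Nash quotient
$\|\nabla\varphi\|_2^2\|\varphi\|_1^{4/3}\|\varphi\|_2^{-10/3}$ is
minimized by the function equal to
$\sinc(\varkappa|x|)-\sinc\varkappa$ on the unit ball and to zero
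outside, where $\sinc s=s^{-1}\sin s$. Consider
\[
  \varphi_*(x)=\frac1{2\lambda_*}
  \Big(1-\frac{\sinc(\sqrt{\lambda_*}|x|)}{\sinc\varkappa}\Big)
  1_{\{\sqrt{\lambda_*}|x|\le\varkappa\}},\qquad
  \lambda_*=\Big(\frac{5\pi\varkappa^3}6\Big)^{2/7}.
\]
Direct integration gives $\|\varphi_*\|_2=1$,
$\|\nabla\varphi_*\|_2^2=\frac35\lambda_*$ and
$\|\varphi_*\|_1=\frac45\lambda_*$. Since
$2\|\nabla\varphi_*\|_2^2=\frac32\|\varphi_*\|_1$, the dilation is
optimal. Hence $\varphi_*$ is a Lipschitz, compactly supported
minimizer in \eqref{eq:F}, and
\begin{equation}
  \label{eq:const}
  \sF=\frac75\lambda_*,\qquad
  \frac{\sF}{2L^2}=c_*\alpha^{2/7}\Lambda^{12/7}.
\end{equation}

\subsection{Analysis of product states}

As in \cite{LL,BH}, we use a Gaussian state for the field. Let
$\mathsf P$ be the projection on $L^2(\R^3;\mathbb C^3)$ with symbol
$1_{\{|k|\le1/\eps\}}P(k)$, and let $\|\cdot\|_{\rm tr}$ be the trace
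norm.

\begin{lemma}
  \label{lem:upper}
  For every real, bounded, compactly supported function $\varphi$,
  \begin{equation}
    \label{eq:up1}
    \inf_{\|\psi\|=1}\Big\langle\psi,\Big(g^2\int\varphi^2|\cA|^2dx
    +2LH_f\Big)\psi\Big\rangle\le
    3\pi^2\eps^3\|\varphi\mathsf P\|_{\rm tr}.
  \end{equation}
  Moreover,
  \begin{equation}
    \label{eq:up2}
    3\pi^2\eps^3\|\varphi_*\mathsf P\|_{\rm tr}\le
    \|\varphi_*\|_1+C\sqrt\eps.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $s_j>0$ be the non-zero eigenvalues of
  $gL^{-1/2}(\mathsf P\varphi^2\mathsf P)^{1/2}$, with real
  orthonormal eigenfunctions $f_j$. Each $f_j$ is a multiple of
  $\mathsf P(\varphi^2f_j)$, so its Fourier transform is bounded and
  compactly supported. The commuting operators $\xi_j=\int
  f_j\cdot\cA\,dx$ are thus well defined, and
  \[
    g^2\int\varphi^2|\cA|^2dx=L\sum_js_j^2\xi_j^2.
  \]
  In the vacuum $\Omega$, the $\xi_j$ are centered and jointly
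  Gaussian, and the above sum has finite expectation.

  Let $\psi$ be the normalization of $\exp(-\frac12\sum_{j\le
  J}s_j\xi_j^2)\Omega$. Commuting $a_\lambda(k)$ through the
  exponential and using the orthonormality of the $f_j$, we find
  $\av{2H_f}_\psi=\sum_{j\le J}s_j^2\av{\xi_j^2}_\psi$. In the state
  $\psi$, the $\xi_j$ are again centered Gaussian variables, with a
  covariance no larger than in the vacuum. The inverse covariance
  matrix of $(\xi_j)_{j\le J}$ is at least $2\,{\rm diag}(s_j)$, so
  that $\av{\xi_j^2}_\psi\le(2s_j)^{-1}$ for $j\le J$. The energy of
  $\psi$ is therefore at most
  \[
    L\sum_{j\le J}s_j+L\sum_{j>J}s_j^2\av{\xi_j^2}_\Omega.
  \]
  As $J\to\infty$, this tends to $g\sqrt L\,\|\varphi\mathsf P\|_{\rm
  tr}$, and \eqref{eq:up1} follows from \eqref{eq:rel}.

  For \eqref{eq:up2}, let $r=\sqrt\eps$ and
  $u_{y,k,\lambda}(x)=u_r(x-y)e^{ik\cdot x}v_\lambda(k)$ for
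  $\lambda=1,2,3$. These coherent states resolve the identity with the
  measure $(2\pi)^{-3}dy\,dk$. Inserting the resolution between
  $\varphi_*$ and $\mathsf P$ yields
  \[
    \|\varphi_*\mathsf P\|_{\rm tr}\le\frac1{(2\pi)^3}
    \int\|\varphi_*u_r(\cdot-y)\|_2\,dy\
    \sum_{\lambda=1}^3\int\|\mathsf Pu_{0,k,\lambda}\|_2\,dk.
  \]
  The integral in $y$ is at most $\|\varphi_*\|_1+Cr$. Set
  $d(k)=(|k|-1/\eps)_+$. The rapid decay of $\hat u$ gives
  \[
    \|\mathsf Pu_{0,k,\lambda}\|_2\le\min\{1,C(1+rd(k))^{-4}\},\qquad
    \|\mathsf Pu_{0,k,3}\|_2\le\frac{C}{r|k|}(1+rd(k))^{-4},
  \]
  where the second bound also uses $|P(k')k|\le|k-k'|$. The integrals
  in $k$ are thus at most $\frac{4\pi}3\eps^{-3}+C\eps^{-2}r^{-1}$ for
  $\lambda=1,2$, and at most $C\eps^{-2}r^{-1}$ for $\lambda=3$. This
  proves \eqref{eq:up2}.
\end{proof}

In a product state with a real electron factor, the term
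$p\cdot\cA+\cA\cdot p$ has zero expectation. Lemma \ref{lem:upper}
therefore implies that
\begin{equation}
  \label{eq:upper}
  \se\le\se_{\rm prod}\le\sF+C\sqrt\eps.
\end{equation}

\subsection{Commutators with the electric field}

The lower bound involves an integer $n\ge8$, to be chosen at the end.
We write $C_n$ for any constant bounded by $Cn^b$ with universal $C$
and $b$. Such constants depend on no other parameter.

Let $0\le\chi\le1$ be a smooth function supported in $[\frac1{2n},1]$,
equal to $1$ on $[\frac1n,1-\frac1n]$, and whose $j$th derivative is
$O(n^j)$ for each $j$. Define
\begin{equation}
  \label{eq:K}
  K(x)=\int\chi(|k|)P(k)e^{ik\cdot x}\frac{dk}{(2\pi)^3},\qquad
  \sigma=3\int_0^1\chi(s)^2s^2ds\in\Big[1-\frac3n,1\Big].
\end{equation}
The matrix $K$ is real, symmetric, even, and divergence free, and its
norm is at most $(6\pi^2)^{-1}$ at every point. It is a Schwartz
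function, and each of its seminorms is bounded by a polynomial in $n$.
Convolution with $K_\eps$ is a contraction on $L^2$.

We introduce the smoothed and rescaled electric field
\[
  z(y)=c(y)+c(y)^*,\qquad
  c(y)=i\sum_{\lambda=1,2}\int\chi(\eps|k|)
  \sqrt{\frac{L|k|}{2(2\pi)^3}}\,v_\lambda(k)a_\lambda(k)
  e^{ik\cdot y}dk.
\]
All the components $z_l(y)$ commute with each other, and so do all the
$\cA_j(x)$. Between the two families, we have
\begin{equation}
  \label{eq:ccr}
  i[g\cA_j(x),z(y)]=g\sqrt L\,K_\eps(x-y)e_j
  =3\pi^2K\Big(\frac{x-y}\eps\Big)e_j=:b_j^x(y),
\end{equation}
where $(e_j)$ is the standard basis of $\R^3$. Note that
\begin{equation}
  \label{eq:b}
  \|b_j^x\|_\infty\le1,\qquad \|b_j^x\|_1\le C_n\eps^3.
\end{equation}
The field energy enters the lower bound only through the next lemma.

\begin{lemma}
  \label{lem:field}
  For every set $U\subset\R^3$ of finite measure,
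  \[
    \int_U|z(y)|^2dy\le2LH_f+\nu|U|.
  \]
\end{lemma}

\begin{proof}
  For $\psi\in D(H_f^{1/2})$, we have
  \[
    \|z_l\psi\|^2\le2\|c_l\psi\|^2+2\|c_l^*\psi\|^2
    =4\|c_l\psi\|^2+2[c_l,c_l^*]\,\|\psi\|^2.
  \]
  By the Plancherel identity,
  $\sum_l\int\|c_l(y)\psi\|^2dy\le\frac L2\av{\psi,H_f\psi}$. Finally,
  $2\sum_l[c_l,c_l^*]\le2L(2\pi)^{-3}\int_{|k|\le1/\eps}|k|\,dk=\nu$.
\end{proof}

We now realize $\cF$ as the $L^2$ space of a Gaussian measure in which
the electric field is diagonal. Then $z$ is a stationary Gaussian
field with smooth paths, and a bounded Borel functional $G(x,z)$ acts
on $L^2(\R^3)\otimes\cF$ by multiplication. We denote by $\Lip(G)$ its
Lipschitz constant in $z$ for the supremum norm, taken uniformly in
$x$.

We identify $\Pi_j$ with the self-adjoint generator of the unitary
group
\[
  e^{is\Pi_j}=\exp\Big(ig\int_0^s\cA_j(x+re_j)\,dr\Big)e^{isp_j}.
\]
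The space $D(\Pi)=\bigcap_jD(\Pi_j)$ contains the form domain of $h$,
on which the generator equals $p_j+g\cA_j(x)$. We write
$\|\Pi\Phi\|^2=\sum_j\|\Pi_j\Phi\|^2$ and
$\av{G}=\av{\Phi,G\Phi}$. The Weyl relations and \eqref{eq:ccr} show
that
\begin{equation}
  \label{eq:flow}
  e^{is\Pi_j}Ge^{-is\Pi_j}=G\circ T^j_s,\qquad
  T^j_s(x,z)=\Big(x+se_j,\ z+\int_0^sb_j^{x+re_j}dr\Big).
\end{equation}
The generator of the flow $T^j_s$ is
\[
  Y_j=\partial_{x_j}+D_j,\qquad
  D_jG(x,z)=\frac{d}{ds}G(x,z+sb_j^x)\Big|_{s=0},
\]
and $|D_jG|\le\Lip(G)$ by \eqref{eq:b}.

\begin{lemma}
  \label{lem:comm}
  Let $G$ be real and bounded, and assume that $G\circ
  T_s^j-G=\int_0^s(Y_jG)\circ T^j_r\,dr$ with $Y_jG$ bounded. Then $G$
  preserves $D(\Pi_j)$ and $i[\Pi_j,G]=Y_jG$. For $\Phi\in D(\Pi_j)$,
  \begin{align}
    \av{Y_jG}&=2\im\av{G\Phi,\Pi_j\Phi},\label{eq:ibp}\\
    \|\Pi_j\Phi\|^2&=\|(\Pi_j-iG)\Phi\|^2+\av{Y_jG-G^2}.
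    \label{eq:square}
  \end{align}
\end{lemma}

\begin{proof}
  By \eqref{eq:flow},
  $e^{is\Pi_j}Ge^{-is\Pi_j}-G=\int_0^se^{ir\Pi_j}(Y_jG)e^{-ir\Pi_j}dr$,
  and the integrand is strongly continuous. Hence $s\mapsto
  e^{is\Pi_j}G\Phi$ is differentiable at $0$, with derivative
  $(Y_jG)\Phi+iG\Pi_j\Phi$. This is the first assertion. The two
  identities follow by expanding the scalar products, which we take to
  be antilinear in the first argument.
\end{proof}

Each functional to which we apply the lemma is bounded, continuous and
piecewise $C^1$ in $x_j$, and $C^1$ under bounded variations of $z$,
with bounded derivatives. The hypothesis then follows from the chain
rule.

\subsection{Analysis of the contraction}
\label{sec:contraction}

Let $0<\ell\le1$ and partition $\R^3$ into the cubes
$Q=\ell(\mathbf a+[0,1)^3)$, $\mathbf a\in\mathbb Z^3$. We define the
truncated field and its local mean square by
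\begin{equation}
  \label{eq:m}
  \zeta_l(y)=n\tanh\frac{z_l(y)}n,\qquad
  m_Q=\frac1{\ell^3}\int_Q|\zeta(y)|^2dy,
\end{equation}
and we set $m(x)=m_Q$ for $x\in Q$. Thus $|\zeta|\le|z|$ and $0\le
m\le3n^2$.

Let $\theta$ be a function of $x$ alone that is constant on each cube
and satisfies $0\le\theta\le n^4$. The vector field with which we
complete the square is
\begin{equation}
  \label{eq:X}
  X(x,z)=\big(K_\eps*(\theta\zeta)\big)(x).
\end{equation}
The truncation makes $X$ bounded. Convolving after the truncation
makes $X$ divergence free, which removes a term of size $\eps^{-1}$
from the commutator.

\begin{lemma}
  \label{lem:pot}
  For every normalized $\Phi\in D(\Pi)$,
  \begin{equation}
    \label{eq:pot}
    \begin{split}
    \|\Pi\Phi\|^2\ge{}&\|(\Pi-iX)\Phi\|^2+
    \Big\langle\sigma\theta(x)-\Big(\theta(x)^2+\frac{\theta(x)}{n^2}
    \Big)m(x)\Big\rangle\\
    &-C_n\Big(\ell\,(1+\|\Pi\Phi\|)+\frac\eps\ell\Big).
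    \end{split}
  \end{equation}
\end{lemma}

\begin{proof}
  By \eqref{eq:square},
  \[
    \|\Pi\Phi\|^2=\|(\Pi-iX)\Phi\|^2+\av q,\qquad
    q=\sum_jY_jX_j-|X|^2.
  \]
  We have $\sum_j\partial_{x_j}X_j=0$, and
  \[
    D_j\zeta_l(y)=\Big(1-\frac{\zeta_l(y)^2}{n^2}\Big)\,
    3\pi^2K_{lj}\Big(\frac{x-y}\eps\Big).
  \]
  Therefore
  \begin{equation}
    \label{eq:q}
    q=\sum_{l=1}^3\Gamma^l_\eps*\Big(\theta\Big(1-\frac{\zeta_l^2}{n^2}
    \Big)\Big)-|X|^2,\qquad \Gamma^l=3\pi^2\sum_{j=1}^3K_{jl}^2.
  \end{equation}
  The kernels $\Gamma^l$ represent the contraction. By the Plancherel
  identity, their mass is
  \[
    \int\Gamma^l\,dx=\frac{3\pi^2}{(2\pi)^3}
    \int\chi(|k|)^2P_{ll}(k)\,dk=\frac\sigma3.
  \]
  Formula \eqref{eq:q} shows that $\|q\|_\infty+\Lip(q)\le C_n$. Let
  $\bar q(x,z)$ be the average of $q(\cdot,z)$ over the cube that
  contains $x$. Lemma \ref{lem:avg} below gives
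  \begin{equation}
    \label{eq:qbar}
    |\av{q-\bar q}|\le C_n\ell\,(1+\|\Pi\Phi\|).
  \end{equation}

  It remains to bound $\bar q$ from below for each fixed $z$. The
  symmetric difference of $Q$ and $Q+y$ has measure at most
  $C\ell^2|y|$. For a kernel $M$ and a bounded function $f$, it
  follows that
  \begin{equation}
    \label{eq:bdry}
    \int_Q|M_\eps*(f1_{Q^c})|+\int_{Q^c}|M_\eps*(f1_Q)|\le
    C\ell^2\eps\,\|f\|_\infty\int|y|\,|M(y)|\,dy.
  \end{equation}
  Let $\theta_Q$ be the value of $\theta$ on $Q$. Taking $M=\Gamma^l$,
  we see that the average over $Q$ of the sum in \eqref{eq:q} differs
  from $\sigma\theta_Q(1-m_Q/(3n^2))$ by at most $C_n\eps/\ell$. Next,
  split $X=K_\eps*(\theta\zeta1_Q)+K_\eps*(\theta\zeta1_{Q^c})$. Both
  terms are bounded by $C_n$. Using \eqref{eq:bdry} with $M=K$ and
  then the contraction property on $L^2$, we get
  \[
    \int_Q|X|^2\le\|K_\eps*(\theta\zeta1_Q)\|_2^2+C_n\ell^2\eps
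    \le\ell^3\theta_Q^2m_Q+C_n\ell^2\eps.
  \]
  Hence $\bar q\ge\sigma\theta-(\theta^2+n^{-2}\theta)m-C_n\eps/\ell$.
  Together with \eqref{eq:qbar}, this proves \eqref{eq:pot}.
\end{proof}

\subsection{Analysis of the remaining kinetic energy}

To obtain the sharp constant, we must recover the whole Laplacian in
\eqref{eq:hom} from the square that is left in \eqref{eq:pot}. For a
normalized $\Phi\in D(\Pi)$, we define
\begin{equation}
  \label{eq:phi}
  \rho(x)=\|\Phi(x)\|_{\cF}^2,\qquad \phi=(u_\ell^2*\rho)^{1/2}.
\end{equation}
Note that $\|\phi\|_2=1$.

\begin{lemma}
  \label{lem:kin}
  The function $\phi$ belongs to $H^1(\R^3)$ and satisfies
  \begin{align}
    \|\nabla\phi\|_2&\le\|(\Pi-iX)\Phi\|
    +C_n\eps\big(\|\Pi\Phi\|+\ell^{-1}\big),\label{eq:kin}\\
    \|\phi-\sqrt\rho\|_2^2&\le C\ell\,\|\Pi\Phi\|.\label{eq:close}
  \end{align}
\end{lemma}

\begin{proof}
  For $y\in\R^3$, let $u^y$ be multiplication by $u_\ell(x-y)$. Then
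  $\phi(y)=\|u^y\Phi\|$ is a Lipschitz function of $y$. Identity
  \eqref{eq:ibp} with $G=(u^y)^2$ gives, for almost every $y$,
  \begin{equation}
    \label{eq:grad}
    \begin{split}
    -\phi(y)\,\partial_j\phi(y)&=\im\av{u^y\Phi,u^y\Pi_j\Phi}\\
    &=\im\av{u^y\Phi,u^y(\Pi_j-iX_j)\Phi}+\av{(u^y)^2X_j}.
    \end{split}
  \end{equation}
  The last term is small because $X$ oscillates. Let $K^{(l)}$ be the
  kernel with symbol $-ik_l|k|^{-2}\chi(|k|)P(k)$, which is a Schwartz
  function since $\chi$ vanishes near $0$. Then
  \[
    X_j=\eps\sum_l\partial_{x_l}R_{jl},\qquad
    R_{jl}=\big(K^{(l)}_\eps*(\theta\zeta)\big)_j,\qquad
    \|R_{jl}\|_\infty+\Lip(R_{jl})\le C_n.
  \]
  Consequently,
  \[
    (u^y)^2X_j=\eps\sum_l\Big(Y_l\big((u^y)^2R_{jl}\big)
    -2u^y(\partial_{x_l}u^y)R_{jl}-(u^y)^2D_lR_{jl}\Big).
  \]
  By \eqref{eq:ibp} and the Cauchy--Schwarz inequality,
  \[
    |\av{(u^y)^2X_j}|\le C_n\eps\,\phi(y)\Big(\|u^y\Pi\Phi\|
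    +\big\||\nabla u^y|\Phi\big\|+\|u^y\Phi\|\Big).
  \]
  We insert this bound in \eqref{eq:grad}, divide by $\phi(y)$ where
  it is positive, and take the norm in $L^2(dy;\R^3)$. Since
  $\nabla\phi=0$ almost everywhere on $\{\phi=0\}$, and since
  $\int(u^y)^2dy=1$ and $\int|\nabla u^y|^2dy=C\ell^{-2}$, we obtain
  \eqref{eq:kin}.

  For $G\in C_c^\infty(\R^3)$, \eqref{eq:ibp} gives
  $|\int\rho\,\partial_jG|\le2\|G\|_\infty\|\Pi\Phi\|$. The total
  variation of $\rho$ is thus at most $C\|\Pi\Phi\|$, so that
  $\|u_\ell^2*\rho-\rho\|_1\le C\ell\|\Pi\Phi\|$. The inequality
  $|\phi-\sqrt\rho|^2\le|\phi^2-\rho|$ yields \eqref{eq:close}.
\end{proof}

We close the section with the averaging lemma used in
\eqref{eq:qbar}. It allows arbitrary correlations between the electron
and the field.

\begin{lemma}
  \label{lem:avg}
  Let $q(x,z)$ be real and bounded, and of class $C^1$ in $x$ and under
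  bounded variations of $z$, with $\Lip(q)<\infty$. Let $\bar q(x,z)$
  be the average of $q(\cdot,z)$ over the cube of side $\ell$ that
  contains $x$. Then, for every normalized $\Phi\in D(\Pi)$,
  \[
    |\av{q-\bar q}|\le C\ell\big(\|q\|_\infty\|\Pi\Phi\|+\Lip(q)\big).
  \]
\end{lemma}

\begin{proof}
  On a cube $Q=\prod_j[a_j,a_j+\ell)$, let $q_j$ be the average of $q$
  over the first $j$ coordinates of $x$, with $z$ held fixed. Thus
  $q_0=q$ and $q_3=\bar q$. Define the corrector on $Q$ by integrating
  in the $j$th coordinate:
  \[
    G_j(x,z)=\int_{a_j}^{x_j}(q_{j-1}-q_j)\,dx_j'.
  \]
  It vanishes at $x_j=a_j$ and at $x_j=a_j+\ell$. The resulting
  function on $\R^3$ is therefore continuous and piecewise $C^1$ in
  $x_j$, and lemma \ref{lem:comm} applies to it in the direction $j$.
  We have $\|G_j\|_\infty\le2\ell\|q\|_\infty$ and
  $|D_jG_j|\le2\ell\Lip(q)$. Away from the faces of the cubes,
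  \[
    q-\bar q=\sum_j\partial_{x_j}G_j=\sum_j(Y_jG_j-D_jG_j).
  \]
  The result follows from \eqref{eq:ibp}.
\end{proof}

\section{Homogenized energy and many particles}
\label{sec:limit}

\subsection{Homogenization theory for the ground state energy}

We now prove theorem \ref{thm:main}. The best choice of $\theta$ in
lemma \ref{lem:pot} is close to $(2m)^{-1}$, but $\theta$ is not
allowed to depend on the field. We therefore begin by localizing the
state to a set on which $m$ is almost deterministic.

Set $\ell=\lceil\eps^{-1/2}\rceil^{-1}$, so that
$\frac12\sqrt\eps\le\ell\le\sqrt\eps$, and let
\[
  \eta=\eps^{1/4}+\nu\le C\delta^{1/28}.
\]

\paragraph{Localization of the electron.}
Take a normalized state $\Psi_0$ with energy at most $\se+1/n$. The
IMS formula
\[
  \int\big\langle u_{n/2}(\cdot-y)\Psi_0,\,h\,u_{n/2}(\cdot-y)\Psi_0
  \big\rangle\,dy=\av{\Psi_0,h\Psi_0}+\frac{4\|\nabla u\|_2^2}{n^2}
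\]
and the translation invariance of $h$ provide a normalized state
$\Psi$ that vanishes for $x\notin U=[0,n)^3$ and has energy at most
$\se+C/n$. The set $U$ is a union of cubes $Q$. By lemma
\ref{lem:field} and $|\zeta|\le|z|$,
\begin{equation}
  \label{eq:step1}
  \|\Pi\Psi\|^2+\Big\langle\Psi,\sum_{Q\subset U}\ell^3m_Q\Psi
  \Big\rangle\le\se+\frac Cn+\nu n^3.
\end{equation}
The operator $H_f$ plays no further role.

\paragraph{Localization of the field.}
Let $\tau=n^{-4}$, and let $w\in C_c^\infty(-1,1)$ be real with
$\sum_{k\in\mathbb Z}w(s-k)^2=1$. For a family $a=(a_Q)_{Q\subset U}$
of non-negative integers, define
\[
  w_a(z)=\prod_{Q\subset U}w\Big(\frac{m_Q}\tau-a_Q\Big).
\]
Since $0\le m_Q\le3n^2$, only finitely many $w_a$ are non-zero, and
$\sum_aw_a^2=1$. The variables $m_Q$ are slow. Indeed, \eqref{eq:b}
gives
\[
  \sum_Q|D_jm_Q|\le\frac2{\ell^3}\int|\zeta|\,|b_j^x|\,dy
  \le C_n\Big(\frac\eps\ell\Big)^3.
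\]
Because $\sum_k(ww')(s-k)=0$, the mixed terms cancel in
$\sum_a|Y_jw_a|^2$, and
\[
  \sum_a|Y_jw_a|^2\le\frac C{\tau^2}\sum_Q|D_jm_Q|^2\le
  C_n\Big(\frac\eps\ell\Big)^6\le C_n\eta.
\]
By lemma \ref{lem:comm}, $\Pi_jw_a\Psi=w_a\Pi_j\Psi-i(Y_jw_a)\Psi$. As
$\sum_aw_aY_jw_a=0$, we deduce that
\[
  \sum_a\|\Pi w_a\Psi\|^2\le\|\Pi\Psi\|^2+C_n\eta.
\]
The $w_a$ commute with the $m_Q$. Hence, for at least one $a$, the
state $\Phi=w_a\Psi/\|w_a\Psi\|\in D(\Pi)$ satisfies \eqref{eq:step1}
with an additional error $C_n\eta$.

For this $a$, let $\mu$ be the function on $U$ equal to $\tau(a_Q+1)$
on $Q$. It does not depend on the field, and $\mu\ge\tau$. For every
field $z$ with $w_a(z)\ne0$, we have
\begin{equation}
  \label{eq:mu}
  \mu-2\tau\le m\le\mu\quad\text{on }U.
\end{equation}
Since $2\tau|U|=2/n$, we arrive at
\begin{equation}
  \label{eq:step2}
  \|\Pi\Phi\|^2+\int_U\mu\,dx\le\se+\frac Cn+C_n\eta.
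\end{equation}
In view of \eqref{eq:upper}, this implies that $\|\Pi\Phi\|\le C_n$.

\paragraph{The homogenized functional.}
Choose $\theta=\sigma/(2\mu)$ on $U$ and $\theta=0$ elsewhere, so that
$0\le\theta\le n^4$. By \eqref{eq:mu}, wherever $\Phi$ does not
vanish,
\[
  \sigma\theta-\Big(\theta^2+\frac\theta{n^2}\Big)m\ge
  \frac{\sigma^2}{4\mu}-\frac1{n^2}.
\]
Let $\rho$ and $\phi$ be as in \eqref{eq:phi}. Since
$\|(\Pi-iX)\Phi\|\le C_n$, squaring \eqref{eq:kin} gives
$\|\nabla\phi\|_2^2\le\|(\Pi-iX)\Phi\|^2+C_n\eta$. Lemma \ref{lem:pot}
then shows that
\[
  \|\Pi\Phi\|^2\ge\|\nabla\phi\|_2^2+\int_U\frac{\sigma^2\rho}{4\mu}\,dx
  -\frac1{n^2}-C_n\eta.
\]
Together with \eqref{eq:step2}, this is the rigorous form of
\eqref{eq:hom}. We eliminate $\mu$ by the inequality
$\sigma^2\rho/(4\mu)+\mu\ge\sigma\sqrt\rho$. As $\rho$ vanishes
outside $U$, we get
\begin{equation}
  \label{eq:step3}
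  \|\nabla\phi\|_2^2+\sigma\|\sqrt\rho\|_1\le\se+\frac Cn+C_n\eta.
\end{equation}
Both $\phi$ and $\sqrt\rho$ are supported in a set of measure at most
$Cn^3$. By \eqref{eq:close},
\[
  \|\phi-\sqrt\rho\|_1\le Cn^{3/2}\big(\ell\,\|\Pi\Phi\|\big)^{1/2}
  \le C_n\eta.
\]
The function $\phi$ is admissible in \eqref{eq:F}, so the left-hand
side of \eqref{eq:step3} is at least $\sigma\sF-C_n\eta$. Recalling
that $\sigma\ge1-3/n$, we have found universal constants $C$ and $b$
such that
\begin{equation}
  \label{eq:lower}
  \se\ge\sF-\frac Cn-Cn^b\eta\qquad\text{for all }n\ge8.
\end{equation}

If $\eta^{-1/(b+1)}\ge8$, we take for $n$ the integer part of this
number and obtain $\se\ge\sF-C\eta^{1/(b+1)}$. Otherwise, the same
bound holds with a larger $C$ because $\se\ge0$. Combining it with
\eqref{eq:upper} and \eqref{eq:const} proves theorem \ref{thm:main},
with $\gamma=1/(28(b+1))$. \qed

\subsection{Weak coupling and bosons}

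Both parts of theorem \ref{thm:cor} follow from theorem \ref{thm:main}
by scaling.

Let $0<\alpha\le1$ and $\Lambda_0=B\alpha^{-5/2}$ with $B\ge2$. For
$\Lambda\ge\Lambda_0$, we have $\delta\le2/B$, and the minimum in (i)
is $\alpha^{2/7}\Lambda^{12/7}$. We fix $B$ so large that
$C\delta^\gamma\le\frac12$ in \eqref{eq:main}. This proves (i) for
$\Lambda\ge\Lambda_0$.

For $\Lambda\le\Lambda_0$, the minimum lies between
$B^{-2/7}\alpha\Lambda^2$ and $\alpha\Lambda^2$. Widely spread
electrons in the photon vacuum give $E\le\alpha\Lambda^2/(2\pi)$. On
the other hand, \eqref{eq:dil} shows that
$\Lambda^{-2}E(\alpha,\Lambda)$ is the infimum of
$H(\alpha,1;\Lambda^{-1})$, which is non-increasing in $\Lambda$. Thus
\[
  \Lambda^{-2}E(\alpha,\Lambda)\ge\Lambda_0^{-2}E(\alpha,\Lambda_0)
  \ge\frac{c_*}2B^{-2/7}\alpha,
\]
which completes the proof of (i).

For (ii), we write
\[
  H_N=\sum_{i=1}^N\Big(\frac12\big(p_i+\sqrt\alpha\,A(x_i)\big)^2
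  +\frac1NH_f\Big).
\]
Each term is a copy of $H(\alpha,\Lambda;1/N)\cong
N^{-2}H(\alpha,N\Lambda;1)$. Bounding the terms separately from below,
and testing with the states $\varphi^{\otimes N}\otimes\psi$, we find
\[
  N^{-1}E(\alpha,N\Lambda)\le E_N^{\rm b}(\alpha,\Lambda)\le
  N^{-1}E_{\rm prod}(\alpha,N\Lambda).
\]
Theorem \ref{thm:main} with cutoff $N\Lambda$ now gives (ii). \qed

\subsection{Fermions}
\label{sec:fermions}

Let $E_N^{\rm f}(\alpha,\Lambda)$ be the ground state energy of $H_N$
on $\big(\bigwedge^NL^2(\R^3;\mathbb C^2)\big)\otimes\cF$. The two spin
states do not enter the Hamiltonian. The bounds of \cite{LL} on this
energy are linear in $N$ and leave the same gap in $\Lambda$ as
\eqref{eq:LL}.

\begin{theorem}
  \label{thm:fermions}
  There are universal constants $c,\delta_0>0$ such that, for
  $\delta(\alpha,\Lambda)\le\delta_0$ and all $N\ge1$,
  \[
    c\le\frac{E_N^{\rm f}(\alpha,\Lambda)}{N\alpha^{2/7}\Lambda^{12/7}}
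    \le c_*(1+C\delta^\gamma).
  \]
\end{theorem}

\begin{proof}
  With the parameters \eqref{eq:param}, $2L^2H_N$ is unitarily
  equivalent to $h_N=T+2LH_f$, where $T=\sum_i(p_i+g\cA(x_i))^2$.

  For the upper bound, take the Slater determinant of $N$ translates
  $\varphi_i$ of $\varphi_*$ with disjoint supports. Its density is
  $\varphi^2$ with $\varphi=\sum_i\varphi_i$, and $\|\varphi\mathsf
  P\|_{\rm tr}\le N\|\varphi_*\mathsf P\|_{\rm tr}$. By lemma
  \ref{lem:upper}, the infimum of $h_N$ is at most
  $N(\sF+C\sqrt\eps)$.

  For the lower bound, we apply lemma \ref{lem:pot} with $n=8$ and
  $\theta=1$, so that $\sigma\ge\frac58$ and $m\le192$. We fix a
  universal $\ell\le1$ with $C_8\ell\le\frac1{16}$, and then
  $\delta_0$ so small that $C_8\eps/\ell\le\frac1{16}$ and
  $\nu\le\frac1{64}$. After dropping the square, \eqref{eq:pot} yields
  the form inequality
  \[
    \frac14\le2\Pi^2+2m(x).
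  \]
  Let $N_Q$ be the number of particles in $Q$. Summation over the
  particles gives
  \begin{equation}
    \label{eq:f1}
    \frac N4\le2T+2\sum_QN_Qm_Q\le
    2T+384\sum_Q(N_Q-4)_++8\sum_{Q:\,N_Q\ge1}m_Q.
  \end{equation}
  For each configuration of the particles, we apply lemma
  \ref{lem:field} to the union of the occupied cubes. This shows that
  \begin{equation}
    \label{eq:f2}
    \sum_{Q:\,N_Q\ge1}m_Q\le\ell^{-3}\,2LH_f+\nu N.
  \end{equation}

  The other sum in \eqref{eq:f1} is controlled by a local exclusion
  principle of the kind introduced in \cite{DL}. We pass to the
  representation in which $\cA$ is multiplication by a smooth random
  field. For a fixed realization, let $h_Q$ be the operator
  $(p+g\cA)^2$ on $L^2(Q)$ with Neumann boundary conditions. By the
  diamagnetic inequality for Neumann conditions \cite{HS}, the heat
  kernel of $h_Q$ is bounded in modulus by that of the Neumann
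  Laplacian. The number of eigenvalues of $h_Q$ in $[0,1]$ is
  therefore at most
  \[
    e\,\Tr e^{-h_Q}\le e\Big(\sum_{k\ge0}e^{-\pi^2k^2}\Big)^3<3.
  \]
  With spin, there are thus at most four one-particle states in $Q$ of
  energy at most $1$. Neumann bracketing and antisymmetry give
  \begin{equation}
    \label{eq:f3}
    \sum_Q(N_Q-4)_+\le T.
  \end{equation}
  From \eqref{eq:f1}, \eqref{eq:f2}, \eqref{eq:f3} and
  $8\nu\le\frac18$, we conclude that
  \[
    \frac N8\le386\,T+8\ell^{-3}\,2LH_f\le Ch_N.
  \]
  Since $L^{-2}$ is a constant multiple of
  $\alpha^{2/7}\Lambda^{12/7}$, the lower bound follows.
\end{proof}

\end{document}
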